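# The Stack Number of Complete Bipartite Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stack layout, or book embedding, arranges the vertices of a graph on a line and distributes the edges over pages so that no page contains a crossing. The number of pages required by $K_{m,n}$ has been open since the work of Bernhart and Kainen in 1979. For $K_{n,n}$, the known bounds were roughly $n/2$ and $2n/3$. We determine this number asymptotically: for all $m\ge n$, it is
$$m+n-\sqrt{m^2+n^2}+o(n).$$
In particular, $K_{n,n}$ has stack number $(2-\sqrt2+o(1))n$. Our lower bound rests on a potential function that can be built from any vertex order. A variant of this function shows that any $n$ red and $n$ blue points in convex position admit a non-crossing alternating path on at least $(4-2\sqrt2)n$ points. This matches the known upper bound and asymptotically settles a problem of Erdős.

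**Keywords.** Stack layout, book embedding, complete bipartite graph, alternating path, necklace folding

## 1 Introduction

An *$\ell$-page stack layout* of a graph $G$ places the vertices in a linear order, the *spine order*, and assigns each edge to one of $\ell$ *pages*. Two edges on the same page must not *cross*, that is, their endpoints must not alternate along the spine. The least possible $\ell$ is the *stack number* $\operatorname{sn}(G)$. We refer to [4, 7] for background and applications.

The complete graph on $N\ge4$ vertices has stack number $\lceil N/2\rceil$ [2], and the maximum over all planar graphs is four [1, 16]. Complete bipartite graphs, already considered by Bernhart and Kainen [2], have proved harder. Muder, Weaver, and West [14] showed that $\operatorname{sn}(K_{m,n})\le\lceil(m+2n)/4\rceil$ and conjectured this bound to be optimal. Enomoto, Nakamigawa, and Ota [8] refuted the conjecture by proving $\operatorname{sn}(K_{n,n})\le\lfloor 2n/3\rfloor+1$. Counting edges gives a lower bound of about $n/2$ for $K_{n,n}$. We know of no later improvement to either constant.

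The question also arises when layouts are extended. Depian, Fink, Ganian, and Nöllenburg [6] studied the complexity of inserting new vertices into a given stack layout without adding pages, including the case of pairwise non-adjacent new vertices. The extremal counterpart asks how many additional pages *guarantee* that $n$ such vertices can be inserted among $m$ old ones. The answer is $\operatorname{sn}(K_{m,n})$, because the vertices within a class of $K_{m,n}$ are interchangeable and can follow any prescribed order.

A related problem concerns a single page. Erdős asked for the longest non-crossing alternating path that is guaranteed among $n$ red and $n$ blue points in convex position; see [11]. The guaranteed number of points on the path was conjectured to be about $4n/3$ [11], and a corresponding conjecture on folding necklaces arose in protein folding [13]. Csóka, Blázsik, Bodor, and Lenger [5] refuted these conjectures with a construction that gives the upper bound $(4-2\sqrt2+o(1))n$. The best lower bound known to us is $(1+\varepsilon)n$ for a small $\varepsilon>0$, due to Mulzer and Valtr [15].

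**Contributions.** We solve both problems asymptotically, for all class sizes. Throughout, let $m\ge n\ge1$ and
$$N=m+n,\qquad R=m+n-\sqrt{m^2+n^2}.$$

**Theorem 1.1.** *We have*
$$R-6\sqrt N\ \le\ \operatorname{sn}(K_{m,n})\ \le\ R+O\!\left(\frac{N\log\log N}{\log N}\right).$$
*Moreover, $\operatorname{sn}(K_{m,n})=R+o(n)$ as $n\to\infty$, uniformly in $m\ge n$.*

A *separated matching* on red and blue points in convex position consists of disjoint red–blue pairs $\{s_i,t_i\}$ that appear in the cyclic order $s_1,\dots,s_\mu,t_\mu,\dots,t_1$.

**Theorem 1.2.** *Any $n$ red and $m$ blue points in convex position admit a separated matching with at least $R$ pairs, and a non-crossing alternating path on at least $2R$ points. Both bounds are tight up to an additive $o(N)$.*

We view a spine order as a walk with steps $\pm1$ and smooth this walk twice, once forwards and once backwards (Section 3). As a warm-up, one smoothing gives the lower bounds of Theorem 1.2 (Section 4). Both together yield edge weights of which each page can carry only about a $1/R$ fraction (Section 5). We then construct matching layouts (Section 6).

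The smoothing itself is classical: it is the play operator of hysteresis theory [10], which is closely related to truncated variation [12]. Our spine order adapts the words that Bukh, Guruswami, and Håstad [3] designed for deletion codes. The constant $2-\sqrt2$ appears on the construction side both there and in [5]. The main new ingredient is the potential that makes these constructions provably optimal. All proofs are self-contained.

## 2 Preliminaries

Let $\Lambda=2(N-R)=2\sqrt{m^2+n^2}$. Direct calculation gives
$$2mn-R^2=R\Lambda,\qquad 0<R<n,\qquad 4R\le\Lambda,\qquad \sqrt2\,N\le\Lambda. \tag{1}$$

**Signs and Walks.** Given a spine order of $K_{m,n}$, we number the vertices $1,\dots,N$ accordingly. The $n$ vertices of one class get sign $+1$ and the other $m$ get sign $-1$. Red and blue points in convex position are treated in the same way. A *run* is a maximal sequence of consecutive vertices of equal sign.

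We repeat the signs with period $N$ and represent vertex $i$ by the interval $(i-1,i)$. Let $x(s)$ be the sign of the vertex containing $s\in\mathbb R$. The *walk* of the order is $f(s)=\int_0^s x$. It satisfies $f(s+N)=f(s)-(m-n)$.

All functions derived from $f$ below are continuous and piecewise linear. Statements about derivatives exclude breakpoints, which do not affect any length or area.

## 3 Smoothing a Spine Order

Fix an arbitrary spine order. We first cut its walk into phases that are monotone up to a tolerance $r$.

A *subdivision* is a strictly increasing sequence $(z_j)_{j\in\mathbb Z}$ of integers, called *turning points*, such that $z_{j+2\nu}=z_j+N$ for some $\nu\ge1$. The intervals $[z_{2j},z_{2j+1}]$ are *rises* and the intervals $[z_{2j+1},z_{2j+2}]$ are *falls*. Both are called *phases*. A vertex is *backward* if it is negative and lies in a rise, or is positive and lies in a fall. Let $D$ be the number of backward vertices per period.

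**Lemma 3.1.** *There are a real $r>0$ and a subdivision with the following properties.*

- *(a) On every rise $[z,z']$, we have $f(z')-f(z)\ge r$. For all $s\le t$ in the rise, we have $f(z)\le f(s)\le f(z')$ and $f(s)-f(t)\le r$. On every fall, the same holds for $-f$.*
- *(b) $\nu r+D=R$. In particular, $r\le R$.*

*Proof.* For $r\ge0$, give each subdivision the score
$$\sum_{j=1}^{\nu}\bigl(f(z_{2j+1})-f(z_{2j})-r\bigr).$$
The maximum score $U(r)$ is a maximum of finitely many affine functions, so it is continuous. Subdividing into runs shows $U(0)=n$, and clearly $U(n)\le0$. Hence $U(r)=n-R$ for some $r>0$. Fix this $r$ and an optimal subdivision.

Every rise gains at least $r$ and every fall loses at least $r$. For $\nu\ge2$, deleting the two endpoints of a violating phase would increase the score. For $\nu=1$, the rise gains $r+U(r)>r$, and the fall loses at least as much because $m\ge n$.

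On each phase, $f$ stays between its two end values. Otherwise, moving a turning point to an interior extremum would increase the score. Finally, suppose that $f$ moves against the direction of a phase by more than $r$. This happens between two interior integer points, and making them turning points increases the score. This proves (a).

The rises of one period gain $n-D$ in total. Thus $n-R=U(r)=n-D-\nu r$, which is (b). ∎

We now follow the walk with two smoother functions, one as late and one as early as possible. On a rise $[z,z']$, set
$$g(s)=\max\Bigl\{f(z)+\tfrac r2,\ \max_{[z,s]}f-\tfrac r2\Bigr\},\qquad
\tilde g(s)=\min\Bigl\{f(z')-\tfrac r2,\ \min_{[s,z']}f+\tfrac r2\Bigr\}.$$
On a fall, apply these formulas to $-f$ and negate the results. Define
$$h=f-g,\quad \tilde h=f-\tilde g,\quad W(s)=s+\int_{z_0}^s|g'|,\quad \tilde W(s)=s+\int_{z_0}^s|\tilde g'|.$$
A point is *pinned* for $h$ if $g'\neq0$ there, and *free* otherwise. We use the same terms for $\tilde h$ and $\tilde g$.

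**Lemma 3.2.** *The functions $h$ and $\tilde h$ are continuous and $N$-periodic, with values in $[-r/2,r/2]$. Furthermore:*

- *(a) At pinned points of $h$, we have $h=xr/2$, $h'=0$, and $W'=2$. At free points, we have $h'=x$ and $W'=1$. The same holds for $\tilde h$ and $\tilde W$, except that $\tilde h=-xr/2$ at pinned points.*
- *(b) In one period, the positive free points and the negative free points of $h$ each have measure $R$, and $h$ has the same atomless distribution on both sets. The same holds for $\tilde h$.*
- *(c) $W(s+N)=W(s)+\Lambda$ and $\tilde W-W=|h-\tilde h|$. At every turning point, $h=\tilde h=\pm r/2$.*

*Proof.* Consider a rise; falls are symmetric. By Lemma 3.1(a), both $g$ and $\tilde g$ move monotonically from $f(z)+r/2$ to $f(z')-r/2$. Both stay within $r/2$ of $f$, and $g\le\tilde g$. This gives continuity, the range, the values at turning points, and $\tilde W-W=|\tilde g-g|=|h-\tilde h|$.

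The function $g$ increases only while it equals $f-r/2$, and $\tilde g$ increases only while it equals $f+r/2$. This gives (a).

The positive pinned points of one period have measure $U(r)=n-R$, so the positive free points have measure $R$. Since $h$ is periodic, every bounded measurable function $\phi$ satisfies
$$\int_{\text{free}}x(s)\,\phi(h(s))\,ds=\int_0^N\phi(h(s))\,h'(s)\,ds=0 .$$
So $h$ has the same distribution on positive and on negative free points. This distribution has no atoms because $|h'|=1$ there. The same argument applies to $\tilde h$, proving (b).

Consequently, $W$ grows by $2R+2(N-2R)=\Lambda$ per period. ∎

For $h^*\in\{-h,\tilde h\}$, define
$$A(h^*)=\bigl\{(s,t)\ :\ x(s)=-x(t)=\operatorname{sgn}\bigl(h(s)+h^*(t)\bigr)\bigr\}.$$

**Lemma 3.3.** *For both choices of $h^*$, the set $A(h^*)\cap[0,N]^2$ has area $R\Lambda$.*

*Proof.* The pairs $(s,t)$ of opposite signs have area $2mn$. If $s$ is pinned, then $h(s)=x(s)r/2$. If $t$ is pinned for $h^*$, then $h^*(t)=-x(t)r/2=x(s)r/2$. In either case, the pair belongs to $A(h^*)$ unless the other point is free and has the opposite extreme value. By Lemma 3.2(b), these exceptions form a null set.

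The remaining pairs consist of two free points and have area $2R^2$. By Lemma 3.2(b), the sum $h(s)+h^*(t)$ has the same atomless distribution for the sign patterns $(+,-)$ and $(-,+)$. The first pattern is counted when the sum is positive and the second when it is negative. So exactly half of this area is counted. The total is $2mn-R^2=R\Lambda$ by (1). ∎

## 4 Every Order Has a Separated Matching of Size $R$

We first apply the smoothing to a single page.

**Theorem 4.1.** *Every cyclic order of $n$ positive and $m$ negative vertices has a separated matching with at least $R$ pairs.*

*Proof.* Call the points of $A(-h)$ *active*, omitting those on breakpoint lines, and let
$$\Phi(s,t)=W(s)+W(t)+|h(s)-h(t)|.$$
By Lemma 3.2(a), $\partial_s\Phi=2$ if $s$ is pinned. If $s$ is free, then $\partial_s\Phi=1+x(s)\operatorname{sgn}(h(s)-h(t))$. Both $\Phi$ and the active set are symmetric. Hence $\Phi$ is non-decreasing in both arguments and has gradient $(2,2)$ at active points.

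Consider the strip $s<t<s+N$. The map $(s,t)\mapsto(t,s+N)$ preserves the strip, the active set, and area, and it increases $\Phi$ by $\Lambda$. The triangle $0\le s<t<N$ and the region $0\le\Phi<\Lambda$ are both fundamental domains for this map. By Lemma 3.3, each contains active area $R\Lambda/2$.

The active points of the strip with $\Phi=y$ form finitely many segments of slope $-1$. Let $L(y)$ be their total length, measured in the $s$-coordinate. Since $\partial_t\Phi=2$ at active points, Fubini's theorem gives
$$\frac12\int_0^\Lambda L(y)\,dy=\frac{R\Lambda}2 .$$
So $L(y)\ge R$ for some $y$.

Two distinct active points on this level cannot satisfy both $s\le s'$ and $t\le t'$, as $\Phi$ would strictly increase between them. We can therefore traverse the segments with $s$ increasing and $t$ decreasing. Starting near the beginning, pick one point after each unit of length. This gives $\mu\ge R$ active points $(s_i,t_i)$ with
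$$s_1<\dots<s_\mu<t_\mu<\dots<t_1<s_1+N.$$
Consecutive terms of this list either differ by at least one or have opposite signs. They thus lie in distinct vertices, which form a separated matching. ∎

To obtain an alternating path on $2\mu$ points, join the blue end of the $i$th pair to the red end of the next pair. This edge lies between the two matching edges, so the path is non-crossing. This proves the lower bounds of Theorem 1.2.

## 5 $K_{m,n}$ Needs $R-6\sqrt N$ Pages

We assign weights to the edges so that the total weight is at least $RZ$, while a page carries little more than $Z$, where
$$Z=\Lambda-2r.$$
By (1) and Lemma 3.1(b), we have $Z\ge\Lambda/2\ge N/\sqrt2$.

### 5.1 The Potential

In this section, the *active* points are those of $A=A(\tilde h)$. Define
$$\Psi(s,t)=W(s)-\tilde W(t)+|h(s)+\tilde h(t)|.$$

**Lemma 5.1.** *The function $\Psi$ has the following properties.*

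- *(a) It is non-decreasing in $s$ and non-increasing in $t$, with gradient $(2,-2)$ at active points.*
- *(b) $\Psi(s+N,t)=\Psi(s,t)+\Lambda=\Psi(s,t-N)$.*
- *(c) $|\Psi(s,t)+\Psi(t,u)-\Psi(s,u)|\le r$ for all $s,t,u$. In particular, $|\Psi(t,t)|\le r$.*

*Proof.* Let $c=\operatorname{sgn}(h(s)+\tilde h(t))$. Then $\partial_s\Psi$ equals $2$ at pinned $s$ and $1+cx(s)$ at free $s$. Likewise, $\partial_t\Psi$ equals $-2$ at pinned $t$ and $-1+cx(t)$ at free $t$. This proves (a), and (b) follows from Lemma 3.2(c).

For (c), write $a=h(s)$, $b=\tilde h(u)$, $y=h(t)$, and $z=\tilde h(t)$. All four lie in $[-r/2,r/2]$. By Lemma 3.2(c), the expression to be bounded is
$$E=|a+z|+|y+b|-|a+b|-|y-z|.$$
From $|a+b|\le|a+z|+|y+b|+|y+z|$, we get
$$E\ge-|y+z|-|y-z|=-2\max\{|y|,|z|\}\ge-r.$$
From $|a+z|\le|a+y|+|y-z|$, we get
$$E\le|a+y|+|b+y|-|a+b|=\max\{|a+b+2y|,|a-b|\}-|a+b|\le r.\qquad∎$$

The error $r$ in (c) may be of order $N$, so we cannot neglect it. We remove it by discarding some active points. A point is *marginal* if its $\Psi$-value is at distance less than $r$ from a multiple of $\Lambda$.

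**Lemma 5.2.** *The marginal active points in $[0,N]^2$ have area at most $2rR$.*

*Proof.* By Lemma 5.1(b), we may instead measure the active points of $\mathbb R^2$ with $|\Psi|<r$, modulo translation by $(N,N)$. If one coordinate is fixed, Lemma 5.1(a) confines the other to a set of measure at most $r$. The points for which $s$ or $t$ lies in a backward vertex therefore contribute at most $2rD$.

For every other point, $s$ and $t$ have opposite signs and neither is backward. They lie in different phases, so some turning point $z$ separates them. Lemma 3.2(c) gives $\Psi(z,z)=r$. If $t<z<s$, then $\Psi(s,t)\ge r$, which is excluded. Hence $s<z<t$.

Since $W'\ge1$ and $W(z)=\tilde W(z)$, we have $\Psi(s,z)\le r-(z-s)$. For fixed $s$, the active $t>z$ with $\Psi(s,t)>-r$ thus have measure at most $\frac12\max\{0,\,2r-(z-s)\}$. Integrating over $s<z$ gives at most $r^2$.

There are $2\nu$ turning points per period. The total area is therefore at most $2rD+2\nu r^2=2rR$ by Lemma 3.1(b). ∎

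### 5.2 From the Potential to Edge Weights

An *arc* is an interval $I=(s,t)$ with $s\le t\le s+N$. Its complement is $\bar I=(t,s+N)$. Set
$$\alpha(I)=-\Psi(s,t)-r,\qquad \beta(I)=\Psi(t,s)-r.$$
By Lemma 5.1, both functions are non-decreasing under inclusion and satisfy
$$\alpha(I)+\beta(\bar I)=\beta(I)+\alpha(\bar I)=Z. \tag{2}$$
By Lemma 5.1(c), they are also *superadditive*: $\alpha(s,t)+\alpha(t,u)\le\alpha(s,u)$, and likewise for $\beta$.

Write $[y]=\min\{Z,\max\{0,y\}\}$. We define a capacity $d$ and a density $w$ on arcs by
$$d=\tfrac12\bigl([\alpha]+[\beta]\bigr),$$
$$w(s,t)=\mathbf 1\bigl[(s,t)\in A,\ 0<\alpha(s,t)<Z\bigr]+\mathbf 1\bigl[(t,s)\in A,\ 0<\beta(s,t)<Z\bigr].$$
Then $0\le d\le Z$ and $0\le w\le2$. By Lemma 5.1(a), almost everywhere
$$\partial_t d\ge w\qquad\text{and}\qquad-\partial_s d\ge w. \tag{3}$$

For $1\le i<j\le N$, the *weight* $\omega(i,j)$ is the integral of $w$ over the square $[i-1,i]\times[j-1,j]$. It vanishes unless $ij$ is an edge of $K_{m,n}$.

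**Lemma 5.3.** *The total weight of all edges is at least $RZ$.*

*Proof.* By Lemma 5.1, $\Psi(s,t)\in[-\Lambda-r,\,r]$ for $0\le s<t\le N$, and $\Psi(s,t)\in[-r,\,\Lambda+r]$ for $0\le t<s\le N$. The active points on any single level of $\Psi$ form a null set. Hence almost every non-marginal active point of $[0,N]^2$ is counted by one of the two terms of $w$. Lemmas 3.3 and 5.2 give total weight at least $R\Lambda-2rR=RZ$. ∎

**Lemma 5.4.** *The capacity $d$ is superadditive.*

*Proof.* Let $I_1=(s,t)$, $I_2=(t,u)$, and $I_3=(u,s+N)$, and write $\alpha_i=\alpha(I_i)$ and $\beta_i=\beta(I_i)$. By (2), $d(s,u)=Z-d(I_3)$. So we must show
$$\sum_{i=1}^3\bigl([\alpha_i]+[\beta_i]\bigr)\le2Z.$$
Only the positive ones among the six values contribute.

For $\{i,j,k\}=\{1,2,3\}$, monotonicity, superadditivity, and (2) give
$$\alpha_i+\beta_j\le Z,\qquad\alpha_i+\alpha_j+\beta_k\le Z,\qquad\beta_i+\beta_j+\alpha_k\le Z.$$
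Call a set of positive values *light* if it has at most one element or has one of these three forms. A light set contributes at most $Z$.

If at most two $\alpha$'s and at most two $\beta$'s are positive, we can split them into two light sets by pairing values with different indices. Otherwise, by symmetry, all three $\alpha$'s are positive.

- Suppose some $\beta$ is positive, say $\beta_3$. Then $\{\alpha_1,\alpha_2,\beta_3\}$ is light. So is the set formed by $\alpha_3$ and the positive values among $\beta_1,\beta_2$.
- Suppose no $\beta$ is positive. Then the sum is at most $\alpha_1+\alpha_2+\alpha_3\le\alpha(s,s+N)\le\Lambda\le2Z$. ∎

### 5.3 Putting Everything Together

Call an edge $ij$ with $i<j$ *long* if $j-i\ge\sqrt N$.

**Lemma 5.5.** *The long edges on any one page have total weight at most $Z+4\sqrt N$.*

*Proof.* For a pair $e=(i,j)$, let
$$\bar d(e)=\int_0^1d(i-\tau,j-\tau)\,d\tau.$$
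The line $t-s=j-i$ cuts the square of $e$ into an inner triangle, where $t-s<j-i$, and an outer triangle. Their weights $\omega^{\rm in}(e)$ and $\omega^{\rm out}(e)$ are each at most one.

Suppose that $e$ arises from $e'$ by moving one endpoint outwards by one. The parallelogram between their two diagonals consists of the outer triangle of $e'$ and the inner triangle of $e$. Integrating (3) over it gives
$$\bar d(e)\ge\bar d(e')+\omega^{\rm out}(e')+\omega^{\rm in}(e). \tag{4}$$
By summing over unit steps, (4) holds whenever the interval of $e'$ is properly contained in that of $e$.

The long edges of a page form a forest under inclusion. We claim that a subtree with root $e$ and $q$ leaves has weight at most
$$\bar d(e)+\omega^{\rm out}(e)+4q-3.$$
For a leaf, this follows from $\omega^{\rm in}(e)\le1$. For an edge with one child, it follows by induction from (4).

Now let $e$ have children $e_1,\dots,e_c$ with $c\ge2$. Their intervals have disjoint interiors, so Lemma 5.4 gives $\sum_i\bar d(e_i)\le\bar d(e)$. By induction, the subtree has weight at most
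$$\bar d(e)+c+(4q-3c)+1+\omega^{\rm out}(e).$$
As $c\ge2$, the claim follows.

By Lemma 5.4 again, the values $\bar d$ of all roots sum to at most $Z$. The leaves are long and have disjoint interiors, so there are at most $\sqrt N$ of them. Summing the claim over the roots proves the lemma. ∎

**Theorem 5.6.** $\operatorname{sn}(K_{m,n})\ge R-6\sqrt N$.

*Proof.* Consider an $\ell$-page layout and the weights defined by its spine order. At most $N^{3/2}$ edges are not long, and each has weight at most two. Lemmas 5.3 and 5.5 give
$$\ell\ \ge\ \frac{RZ-2N^{3/2}}{Z+4\sqrt N}\ \ge\ R-\frac{2N^{3/2}+4R\sqrt N}{Z}\ \ge\ R-6\sqrt N,$$
where we used $R\le N/2$ and $Z\ge N/\sqrt2$. ∎

## 6 $K_{m,n}$ Fits on $R+o(N)$ Pages

We build the spine from $k$ blocks, any two of which admit only small monotone matchings. We then turn this property into a page assignment. All $O$-constants in this section are absolute.

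### 6.1 The Spine Order

Let $p_+=n/N$, $p_-=m/N$, and $\lambda=R/N$. By (1), $\lambda^2-2\lambda+2p_+p_-=0$ and $0<\lambda<p_+\le p_-$. For a sign $c$, define
$$\gamma_c=\frac{\lambda}{p_{-c}},\qquad\rho_c=\frac{1-\gamma_c}{2-\gamma_c},\qquad\theta_c=\frac{(p_c-\lambda)(2p_{-c}-\lambda)}{\lambda}.$$
The equation for $\lambda$ gives $\theta_++\theta_-=1$, so all these numbers lie in $(0,1)$. Moreover, $\theta_c(1-2\rho_c)=p_c-\lambda$. Summing this identity over both signs gives the first equation below, and the second then follows:
$$\theta_+\rho_++\theta_-\rho_-=\lambda,\qquad\theta_c(1-\rho_c)+\theta_{-c}\rho_{-c}=p_c. \tag{5}$$

Fix an integer $k\ge2$. For $u\in\{1,\dots,k\}$, let $a_u=k^{u+1}$ and $b_u=k^{2k+2-u}$, and put $B=b_1$. In the sequence
$$a_1<\dots<a_k<b_k<\dots<b_1,$$
consecutive terms differ by a factor of $k$.

Following [3], we define an infinite word $X_u$ of period $b_u$. One period consists of $b_u/a_u$ *cells* of length $a_u$. The first $\lfloor\theta_+b_u/a_u\rfloor$ cells have type $+$ and the others have type $-$. A cell of type $c$ ends with $\lfloor\rho_ca_u\rfloor$ letters $-c$, called *dirt*, and all its other letters are $c$.

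A *stretch* is a maximal sequence of consecutive cells of equal type, and a *window* is an interval of positions. The construction and (5) give two estimates.

- **(W1)** A window of $X_u$ of length $\xi$ contains $p_c\xi+O(\xi/k+b_u)$ letters $c$, and $\lambda\xi+O(\xi/k+b_u)$ dirt letters.
- **(W2)** If the window lies in a stretch of type $c$, it contains $\rho_c\xi+O(\xi/k+a_u)$ dirt letters.

**Lemma 6.1.** *Let $u<v$. Consider windows of $X_u$ and $X_v$ of lengths $\xi$ and $\eta$, and a matching between them that joins opposite letters and either preserves or reverses the order. Then the matching has size at most*
$$\lambda(\xi+\eta)+O\bigl((\xi+\eta)/k+B\bigr).$$

*Proof.* Split the matching into *groups* according to the stretch of $X_u$ used. Split each group into *subgroups* according to the run of $X_v$ used. There are $O(\xi/b_u+1)$ groups and $O(\xi/b_u+\eta/a_v+1)$ subgroups. Distinct groups span disjoint windows in both words, and so do distinct subgroups.

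Consider a subgroup in a stretch of type $c$. Let its windows in $X_u$ and $X_v$ have lengths $\xi'$ and $\eta'$, and let the first contain $\delta$ dirt letters.

If its run in $X_v$ has sign $c$, then the subgroup uses only dirt of $X_u$ and has size at most $\delta$. If the run has sign $-c$, its size is at most
$$\begin{aligned}
\min\{\eta',\xi'-\delta\}&\le\gamma_c\eta'+(1-\gamma_c)(\xi'-\delta)\\
&=\gamma_c\eta'+\delta+(2-\gamma_c)(\rho_c\xi'-\delta)\\
&\le\gamma_c\eta'+\delta+O(\xi'/k+a_u),
\end{aligned}$$
where the last step uses (W2).

Now take a group whose window in $X_v$ has length $\eta''$. The terms $\gamma_c\eta'$ of its subgroups count only letters $-c$ of that window. By (W1) and $\gamma_cp_{-c}=\lambda$, they sum to at most $\lambda\eta''+O(\eta''/k+b_v)$. Over the whole matching, the terms $\delta$ sum to at most $\lambda\xi+O(\xi/k+B)$, again by (W1).

The remaining errors are $O(b_v)$ per group and $O(a_u)$ per subgroup. Since $b_v\le b_u/k$ and $a_u\le a_v/k$, they total $O((\xi+\eta)/k+B)$. ∎

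Let $L=\lfloor N/k\rfloor$ and $N'=kL$. Our preliminary spine is the concatenation of $k$ *blocks*, where block $u$ consists of the first $L$ letters of $X_u$. Put
$$\Delta=N/k+kB.$$
By (W1), this spine has $n+O(\Delta)$ positive and $m+O(\Delta)$ negative vertices.

### 6.2 The Page Assignment

**Lemma 6.2.** *The complete bipartite graph on the preliminary spine has a layout with $R+O(\Delta)$ pages.*

*Proof.* The edges inside blocks need at most $L$ pages: page $i$ takes those whose left endpoint is the $i$th vertex of its block.

For the other edges, repeat the spine with period $N'$, and let $J(i)=\lceil i/L\rceil$ be the block index of position $i$. A *pair* is a tuple $(i,j)$ of positions with opposite signs and $J(i)<J(j)<J(i)+k$. Write $(i,j)\prec(i',j')$ if $i<i'$ and $j<j'$. A *chain* is a $\prec$-increasing sequence of pairs that all join the same two blocks.

By Lemma 6.1, there are a real $\lambda'=\lambda+O(1/k)$ and an integer $K=O(B)$ such that every chain from $(i_1,j_1)$ to $(i,j)$ has at most
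$$\lambda'(i-i_1+j-j_1)+K$$
pairs. By increasing $\lambda'$ by less than $1/N'$, we may assume that $\lambda'N'$ is an integer.

Let $\varphi_0(i,j)$ be the maximum of $\mu+\lfloor\lambda'(i_1+j_1)\rfloor$ over all chains ending in $(i,j)$, where $\mu$ is the length of the chain and $(i_1,j_1)$ is its first pair. Then
$$\lambda'(i+j)<\varphi_0(i,j)\le\lambda'(i+j)+K. \tag{6}$$
Define
$$\varphi(i,j)=\varphi_0(i,j)+(K+1)\bigl(J(i)+J(j)\bigr).$$

The function $\varphi$ is strictly increasing with respect to $\prec$. For two pairs that join the same blocks, this holds because a chain can be extended. Otherwise, $J(i)+J(j)$ increases by at least one, and the claim follows from (6).

The map $(i,j)\mapsto(j,i+N')$ sends chains to chains. Therefore
$$\varphi(j,i+N')=\varphi(i,j)+P,\qquad\text{where }P=\lambda'N'+(K+1)k=R+O(\Delta).$$

Assign each remaining edge $ij$, with $1\le i<j\le N'$, to page $\varphi(i,j)\bmod P$. If two such edges cross, say $i<i'<j<j'$, then
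$$(i,j)\prec(i',j')\prec(j,i+N').$$
Hence $\varphi(i,j)<\varphi(i',j')<\varphi(i,j)+P$, and the two edges lie on different pages. ∎

### 6.3 Proofs of the Main Theorems

For large $N$, choose $k=\lfloor\log N/(5\log\log N)\rfloor$. Then $B\le N^{2/5+o(1)}$ and $\Delta=O(N\log\log N/\log N)$. We obtain the *final spine*, with class sizes exactly $n$ and $m$, by deleting and inserting $O(\Delta)$ vertices.

*Proof of Theorem 1.1.* The lower bound is Theorem 5.6. For the upper bound, apply Lemma 6.2 and give each inserted vertex one new page for its incident edges.

If $m\le n\log\log n$, both error terms are $o(n)$. For larger $m$, let $m'=\lfloor n\log\log n\rfloor$. We have $n-n^2/(2m)\le R\le n$, and the same inequality holds with $m'$ in place of $m$. Thus $R=n-o(n)$ and
$$n-o(n)\le\operatorname{sn}(K_{m',n})\le\operatorname{sn}(K_{m,n})\le n.\qquad∎$$

*Proof of Theorem 1.2.* The lower bounds were proved in Section 4. For $m=n$, tightness is due to [5]. We include the short deduction from Lemma 6.1, which covers all class sizes.

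Consider a separated matching on the preliminary spine. At most two blocks contain both ends of one of its pairs, which accounts for at most $L$ pairs. The other pairs split into $O(k)$ order-reversing matchings, each between two distinct blocks, with pairwise disjoint windows. By Lemma 6.1, the matching has size at most $R+O(\Delta)$. This bound carries over to the final spine, which also has only $O(\Delta)$ runs.

Now take a non-crossing alternating path on $q$ points of the final spine, and ignore all other points. Every initial part of the path occupies a circular interval, since otherwise an edge would separate two unvisited points. Each edge therefore joins either two consecutive points or the two ends of the current interval.

There are $O(\Delta)$ edges of the first kind, as each spans its own sign change. The edges of the second kind are nested. Taking every second edge of the path and discarding those of the first kind leaves a separated matching of size at least $q/2-O(\Delta)$. Hence $q\le2R+O(\Delta)$. ∎

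## 7 Concluding Remarks

The quantity $m+n-\sqrt{m^2+n^2}$ governs both the number of pages of $K_{m,n}$ and the size of the largest separated matching that every two-colored order must contain. Our results are asymptotic, and the exact value of $\operatorname{sn}(K_{m,n})$ remains open. The error terms in Theorem 1.1 are far apart, so a natural next question is the order of $\operatorname{sn}(K_{n,n})-(2-\sqrt2)n$.

It would also be interesting to treat complete multipartite graphs, where the walk becomes higher-dimensional. Finally, the words of [3] were designed for binary codes that correct adversarial deletions, whose zero-rate threshold is studied in [9]. Our arguments average over all relative shifts of a cyclic word, whereas codes require a bound for two words at one fixed shift. A localized version of the potential $\Psi$ may show that the construction of [3] is optimal in that setting as well.
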